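\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\cc}{{\mathbf c}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Alt}{{\rm Alt}}
\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\val}{{\rm val}\,}
\newcommand{\ov}{\overline}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1.}\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\centerline{\bf Cellularity of endomorphism algebras of}
\centerline{\bf parabolic permutation modules}
\bigskip
\centerline{Claude. Autonomous unpublished manuscript}

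\section*{Abstract}

Let $W$ be a finite Coxeter group and let $\OO$ be the ring generated by the numbers $2\cos(2\pi/m_{st})$, so that $\OO=\Z$ for a Weyl group. We prove that $\End_W(\OO\Omega)$ is cellular for every finite $W$-set $\Omega$ with parabolic point stabilisers. More generally, the Hecke algebra of $W$ and all its $q$-Schur algebras are cellular over $\OO[v_s^{\pm1}]$, with independent parameters. This extends a theorem of Donkin on symmetric groups, and removes from theorems of Geck and of Cui, Luo and Xu the hypothesis that the bad primes are invertible. The ring $\OO$ cannot be made smaller.

\section{Introduction}

Let $(W,S)$ be a finite Coxeter system, let $m_{st}$ be the order of $st$, and put $\OO=\Z[2\cos(2\pi/m_{st}):s,t\in S]$. Call a finite $W$-set $\Omega$ {\it parabolic} if all its point stabilisers are parabolic subgroups. For $W=\Sym(n)$ these are the Young sets, and Donkin \cite[Theorem 6.3]{Do} proved that $\End_W(\Z\Omega)$ is then cellular. We prove that $\End_W(R\Omega)$ is cellular for every $W$, every parabolic $\Omega$ and every commutative $\OO$-algebra $R$, Corollary \ref{perm}. This is a specialisation of our main result, Theorem \ref{main}, which says the same of the $q$-Schur algebras of $W$ with arbitrary invertible parameters $v_s$. The Hecke algebra itself is one of these. We also obtain a criterion for quasi-heredity, Corollary \ref{qh}.

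The closest earlier results require the bad primes to be invertible. Under that hypothesis Geck \cite{Ge07,Ge09} proved that Hecke algebras of finite Coxeter groups are cellular, and Cui, Luo and Xu \cite{CLX} extended this to the one-parameter $q$-Schur algebras of Weyl groups. Without it, cellularity is known for Hecke algebras of types $A$ and $B$ and of dihedral type \cite{DJM,GL}, and for Schur algebras of type $B$ \cite{MW}. As far as we know, our result is new even for the group ring $\Z W$ in types $D_n$ and $E_n$.

We follow Geck in transporting a basis from Lusztig's asymptotic ring $J$. Once the bad primes are inverted, $J$ is a product of matrix rings. The new point is that $J$ is already cellular over $\OO$, Theorem \ref{Jcell}. In the classical types we recognise $J$ as a deformed arc algebra and adapt the basis of Brundan and Stroppel \cite{BS}. For the families of exceptional Weyl groups we use Donkin's theorem, with a change of order forced by a dihedral stabiliser. The remaining families are treated one prime at a time, in the spirit of Gyoja \cite{Gy} and Malle and Rouquier \cite{MR}. We rely on published descriptions of left cells and generic degrees, which are stated where they are used.

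\section{Preliminaries}

Let $A$ be the Laurent polynomial ring over $\OO$ in indeterminates $v_s$, $s\in S$, where $v_s=v_t$ exactly when $s$ and $t$ are conjugate. The Hecke algebra $\HH$ has $A$-basis $T_w$, quadratic relations $(T_s-v_s)(T_s+v_s^{-1})=0$ and anti-involution $T_w^*=T_{w^{-1}}$. For $I\subseteq S$ put $x_I=\sum_{w\in W_I}v_wT_w$, where $v_w$ is the product of the $v_s$ along a reduced word for $w$. For a finite list $\mathbf I=(I_\alpha)$ of subsets of $S$ and a commutative $A$-algebra $R$ we have the $q$-Schur algebra
$$S_R(\mathbf I)=\End_{\HH_R}\Big(\bigoplus_\alpha x_{I_\alpha}\HH_R\Big).$$
Evaluation at $x_{I'}$ identifies $\Hom(x_{I'}\HH_R,x_I\HH_R)$ with $x_I\HH_R\cap\HH_Rx_{I'}$, and the composite of $hx_{I'}$ with $b$ is $hb$. This intersection is free on the sums $\sum v_wT_w$ over the $(W_I,W_{I'})$-double cosets. Hence $S_R(\mathbf I)=R\otimes_AS_A(\mathbf I)$, and $*$ induces an anti-involution of $S_R(\mathbf I)$.

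A basis $C^\lambda_{s,t}$ ($\lambda\in\Lambda$, $s,t\in N(\lambda)$) is {\it cellular} \cite{GL} if $(C^\lambda_{s,t})^*=C^\lambda_{t,s}$ and $aC^\lambda_{s,t}\equiv\sum_{s'}r_a(s',s)C^\lambda_{s',t}$ modulo basis elements with an earlier label, where $r_a(s',s)$ does not depend on $t$. For us $\Lambda$ is totally ordered, and its initial segments span ideals.

We use Donkin's theorem in the following form, \cite[Corollary 4.4 and Section 5]{Do}. It rests on work of Green \cite{Gr}.

\begin{theorem}\label{donkin}
Let $\Omega$ be a Young $\Sym(n)$-set containing an orbit $\Sym(n)/\Sym(\lambda)$ for each partition $\lambda$, and let $e_\lambda\in E=\End_{\Sym(n)}(\Z\Omega)$ be the projection onto it. Let $\sigma$ be a set of partitions closed upwards under dominance. Then $\sum_{\lambda\in\sigma}Ee_\lambda E$ is the set of elements which kill the isotypic components of $\Q\Omega$ labelled outside $\sigma$.
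\end{theorem}

Until Section 8, $W$ is irreducible and not dihedral. So $\OO$ is $\Z$ or $\Z[(1+\sqrt5)/2]$, a principal ideal domain. We write $K$ for its field of fractions. In types $B_n$ and $F_4$ we allow two settings: equal parameters, or the two parameters above with a lexicographic order on monomials. In all these cases Lusztig's properties P1--P15 hold; see \cite[Section 2.3]{Ge09} and \cite[Theorem 5.3]{Ge11}. Let $c_w$ be the Kazhdan--Lusztig basis, with $c_s=T_s+v_s^{-1}$, and let $J$ be the asymptotic ring, with coefficients in $\OO$. We need the following from \cite[Chapters 8 and 18--20]{Lu03}.

\medskip
(J1) $J$ has a basis $t_w$, an anti-involution $t_w^*=t_{w^{-1}}$ and a trace $\tau$ with $\tau(t_xt_y^*)=\delta_{xy}$. It is the product of rings $J_\cc$, one for each two-sided cell $\cc$. There are orthogonal idempotents $e_\Gamma=e_\Gamma^*$ with sum $1$, one for each left cell $\Gamma$, and $e_\Gamma J$ is spanned by the $t_w$ with $w\in\Gamma^{-1}$.

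(J2) Let $\psi:A\otimes J\to\HH$ be the linear map $t_w\mapsto c_w$. There is a homomorphism $\phi:\HH\to A\otimes J$ such that, for $j\in J_\cc$, we have $h\psi(j)\equiv\psi(\phi(h)j)$ modulo the $c_w$ whose $a$-value exceeds that of $\cc$. The determinant of $\phi$ has leading coefficient $\pm1$.

(J3) Putting all $v_s=1$ in $\phi$ gives $\OO W\subseteq J$ and $KW=K\otimes J$. The module $Je_\Gamma$ affords the character of $\Gamma$. We have $\tau=\sum_\chi\chi/f_\chi$, where $f_\chi$ is the leading coefficient of the Schur element of $\chi$.

(J4) The $c_w$ such that $I$ lies in the left descent set of $w$ form a basis of $x_I\HH$. The left descent set is constant on each $\Gamma^{-1}$.

\medskip
The irreducible characters of $J_\cc$ form the {\it family} of $\cc$. Suppose that $W$ is a Weyl group with equal parameters, and that $\cc$ is not one of the three exceptional cells of $E_7$ and $E_8$. Lusztig \cite{Lu84,Lu87} attaches a finite group $G$ to $\cc$ and a subgroup $G_\Gamma$ to each left cell in $\cc$. Let $X=\coprod_\Gamma G/G_\Gamma$. Then $J_\cc$ is isomorphic to the convolution ring $K_G(X\times X)$ of equivariant vector bundles. This was conjectured in \cite[3.15]{Lu87} and proved in \cite{BFO}; see also \cite{LO}.

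For $a\in K_G(X\times X)$, $g\in G$ and $x,y$ in the fixed point set $X^g$, let $a_g(x,y)$ be the trace of $g$ on the fibre at $(x,y)$. The maps $a\mapsto a_g$ identify $\mathbb C\otimes K_G(X\times X)$ with $\prod_g\End_{Z(g)}(\mathbb CX^g)$. Here $g$ runs over the conjugacy classes and $Z(g)$ is the centraliser.

\section{Basic Constructions}

Let $E$ be an $\OO$-order in a split semisimple algebra with simple modules $V_\chi$, and choose a total order on the $\chi$. The {\it $\chi$-layer} of a lattice $N\subseteq K\otimes E$ is the image in $\End(V_\chi)$ of the set of elements of $N$ which kill $V_{\chi'}$ for all $\chi'$ later than $\chi$. A lattice in $\End(V)=V\otimes V^*$ {\it factorises} if it has the form $L\otimes L'$. We call $E$ {\it good} if, for some total order, all its layers factorise.

A lattice factorises if and only if its left order is maximal, so the property may be checked after completion at each prime. It passes from the layers of $E$ to those of $eEe$, for an idempotent $e$, and is invariant under Morita equivalence. We often use the following remark.
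$$\text{If $\dim eV_\chi=1$, then the image of $EeE$ in $\End(V_\chi)$ factorises.}\eqno(1)$$
Indeed it is the tensor product of the images of $Ee$ and $eE$. By (1) and Theorem \ref{donkin}, the layers of $\End_{\Sym(n)}(\Z\Omega)$ factorise for every Young set $\Omega$ and every order in which more dominant partitions come earlier.

\begin{lemma}\label{basis}
If $J_\cc$ is good then it has a cellular basis in which $C^\chi_{s,t}\in e_\Gamma Je_{\Gamma'}$, with $\Gamma$ depending only on $(\chi,s)$ and $\Gamma'$ only on $(\chi,t)$.
\end{lemma}

\begin{proof}
We have $\tau(aa^*)>0$ for $a\ne0$. Hence $*$ preserves each factor $\End(V_\chi)$, and is there the adjoint for a symmetric form. Using the form we write $\End(V_\chi)=V_\chi\otimes V_\chi$, and $*$ becomes the flip. The $\chi$-layer is stable under the flip, so it equals $\gamma L\otimes L$ for some $\gamma\in K$ and some $J$-stable lattice $L$. Let $(l_s)$ be a union of bases of the $e_\Gamma L$.

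We lift $\gamma l_s\otimes l_t$ to an element $C^\chi_{s,t}$ of the appropriate $e_\Gamma Je_{\Gamma'}$ which kills all later modules, by induction on $\chi$. For $s\ne t$ we can arrange that $(C^\chi_{s,t})^*=C^\chi_{t,s}$. If $C$ is a lift for $s=t$, then $C-C^*$ is a skew element of the span of the earlier basis elements. These are permuted by $*$, so $C-C^*=y-y^*$ with $y$ in that span. We take $C^\chi_{s,s}=C-e_\Gamma ye_\Gamma$. The multiplication rule is given by the action of $J$ on $L$.
\end{proof}

Call a cellular basis of $\HH$ {\it adapted} if for each $I\subseteq S$ there are subsets $N_I(\lambda)\subseteq N(\lambda)$ such that $x_I\HH$ is spanned by the $C^\lambda_{s,t}$ with $s\in N_I(\lambda)$.

\begin{proposition}\label{transfer}
{\rm(i)} If every $J_\cc$ is good then $\HH$ has an adapted cellular basis.

{\rm(ii)} For any $W$, if $\HH$ has an adapted cellular basis then every $S_A(\mathbf I)$ is cellular.
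\end{proposition}

\begin{proof}
(i) Apply $\psi$ to the bases of Lemma \ref{basis}, listing the two-sided cells by decreasing $a$-value. As $\psi$ commutes with $*$, the result is cellular by (J2). It is adapted by (J1) and (J4).

(ii) The $C^\lambda_{s,t}$ with $s\in N_I(\lambda)$ and $t\in N_{I'}(\lambda)$ form a basis of $x_I\HH\cap\HH x_{I'}$. So $S_A(\mathbf I)$ has a basis with index sets $\coprod_\alpha N_{I_\alpha}(\lambda)$, compatible with $*$. Composition on the left with $hx_I$ is left multiplication by $h$. The multiplication rule therefore follows from that in $\HH$.
\end{proof}

\section{Families of classical type}

Let $W$ have type $B_n$ or $D_n$, with equal parameters. The group $G$ of $\cc$ is elementary abelian, of order $2^{m-1}$ say. Let $\hat G$ be its dual. For a non-crossing perfect matching $a$ of $\{1,\dots,2m\}$, let $L_a$ be the set of those unions of arcs of $a$ which do not contain $1$. Lusztig's description of the left cells is as follows (\cite[4.5, 4.6]{Lu84}, \cite{Lu87}, \cite[Sections 1, 2]{Lu19}). One can identify $G\times\hat G$ with the group of even subsets of $\{2,\dots,2m\}$, under symmetric difference, so that each $G_\Gamma\times G_\Gamma^\perp$ is one of the $L_a$.

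\begin{proposition}\label{classical}
The ring $J_\cc$ is good.
\end{proposition}

\begin{proof}
We may assume that $X$ has one orbit $G/G_a$ for each matching $a$ that occurs. Let $e_a$ be the corresponding idempotent. For $\lambda=(g,\sigma)\in G\times\hat G$ let $V_\lambda$ be the $\sigma$-isotypic part of $\mathbb RX^g$. It has an orthonormal basis $u_a=[G:G_a]^{-1/2}\sigma|_{G/G_a}$, indexed by the $a$ with $\lambda\in L_a$.

Draw $a$ below a horizontal line and $b$ above it, and let $c$ be the number of circles formed. Then $L_a\cap L_b$ consists of the unions of circles not passing through $1$, and has order $2^{c-1}$. An irreducible bundle on $G/G_a\times G/G_b$ is given by a coset $kG_aG_b$ and a character $\xi$ of $G_a\cap G_b$. Its matrix coefficient between $u_a$ and $u_b$ in $V_\lambda$ is
$$\xi(g)\sigma(k)\,\frac{(|G_a||G_b|)^{1/2}}{|G_a\cap G_b|}=\xi(g)\sigma(k)\,2^{(m-c)/2}.$$
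Thus, as a lattice of functions of $\lambda$, the group $e_aJe_b$ is $2^{(m-c)/2}$ times the character ring of $L_a\cap L_b$.

Given $\lambda$, label the point $i$ with the sign $(-1)^{i-1}$ if $i\notin\lambda$, and with the opposite sign if $i\in\lambda$. If $\lambda\in L_a\cap L_b$ then each arc has ends of opposite signs. So we may orient the circles, passing downwards through the points $+$ and upwards through the points $-$. An arc or a circle is clockwise exactly when its leftmost point is labelled $-$. Let $d(a,\lambda)$ be the number of clockwise arcs of $a$, and $k$ the number of clockwise circles. A circle with $2l$ arcs has total turning $\pm2\pi$, so it has $l+1$ clockwise arcs if it is clockwise and $l-1$ otherwise. Hence, as in \cite[Section 2]{BS},
$$d(a,\lambda)+d(b,\lambda)=m-c+2k.\eqno(2)$$

For a circle $C$ not through $1$, let $\epsilon_C(\mu)$ be $1$ or $-1$ according as $\mu$ orients $C$ clockwise or not. Up to sign, the $\epsilon_C$ form a basis of the dual group of $L_a\cap L_b$. Put $F_\lambda=\prod(1+\epsilon_C)$, the product being over the circles which are clockwise for $\lambda$. The $F_\lambda$, $\lambda\in L_a\cap L_b$, form a $\Z$-basis of the character ring.

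Let $\mu$ precede $\lambda$ if $\mu$ has the label $-$ at the first point where they differ. Then $F_\lambda$ vanishes at all $\mu$ later than $\lambda$, and $F_\lambda(\lambda)=2^k$. By (2), the $\lambda$-layer is spanned by the elements $2^{d(a,\lambda)/2}u_a\otimes2^{d(b,\lambda)/2}u_b$. So it factorises.
\end{proof}

\section{Families attached to symmetric groups}

For a Weyl group of exceptional type we have $G=\Sym(n)$ with $n\le5$. Each $G_\Gamma$ is either a Young subgroup, non-trivial if $n\ge4$, or dihedral of order $8$ \cite{Lu87}. So the following result applies to $J_\cc$.

\begin{proposition}\label{symmetric}
For every $G$-set $X$ with such stabilisers, $\KK=K_G(X\times X)$ is good.
\end{proposition}

\begin{proof}
We may assume that $X$ has exactly one orbit of each permitted kind. These are the $X_\lambda=G/\Sym(\lambda)$ and, for $n\ge4$, the orbit $X_\Delta=G/\Delta$, where $\Delta=Z(z)$ and $z=(12)(34)$. We regard $X_\Delta$ as the set of double transpositions. Let $e_\lambda$, $e_\Delta$ be the corresponding idempotents. Up to conjugacy, the stabiliser of a pair of points is a Young subgroup, $\Delta$, $\langle z\rangle$, or the four-group $\{1,z,u,u'\}$, where $u=(13)(24)$ and $u'=(14)(23)$.

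List the classes of $G$ by increasing number of cycles. For the moment, order the simple modules first by the class they belong to. The layers belonging to $g$ are then those of the lattice
$$\KK(g)=\{a_g: a\in\KK,\ a_h=0\text{ for all classes $h$ later than }g\}.$$

\step{1} {\it If $g$ is neither a double transposition nor the identity, the layers of $\KK(g)$ factorise for a suitable order. Also $\KK(1)=\End_G(\Z X)$.}

Let $N$ be the product of the cycle lengths of $g$, and let $H$ be the stabiliser of a pair. Consider the virtual characters of $H$ vanishing on the classes later than $g$. We claim that their values on the $H$-classes of conjugates of $g$ are arbitrary, independent multiples of $N$.

For a Young subgroup, use the basis given by products of monomial symmetric functions. The basis element labelled by a class takes on that class the product of its cycle lengths, and vanishes on all other classes with at least as many cycles. This proves the claim in that case. For the other $H$ we need only consider the identity, and the transpositions and $4$-cycles of $\Delta$. There the values are the multiples of $1$, $2$ and $4$ respectively.

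The $H$-classes in question, for the various orbits of pairs, correspond to the $Z(g)$-orbits on $X^g\times X^g$. So $\KK(g)=N\cdot\End_{Z(g)}(\Z X^g)$. Now $Z(g)=\langle g\rangle\times C$, where $C$ is the symmetric group on the letters fixed by $g$. For $g\ne1$, the set $X^g$ is a Young $C$-set, and we use the dominance order. If $n\le3$ this also applies to $g=1$, and the proof is complete. From now on $n$ is $4$ or $5$.

\step{2} {\it The layers of $\KK(z)$ factorise for a suitable order.}

The $\Delta$-orbits in $X^z$ are of three kinds: single points; pairs with stabiliser $\langle(12),(34)\rangle$, which we call {\it even}; and the pair $\{u,u'\}\subseteq X_\Delta$. So three linear characters of $\Delta$ occur: the trivial one, $\eta$ from the even pairs, and $\eta'$ from $\{u,u'\}$.

Consider virtual characters vanishing on the identity and on transpositions. For $\Delta$, their values at $(z,u)$ fill out $4\Z\times2\Z$. For $\langle z\rangle$, the values at $z$ fill out $2\Z$. For the four-group, the values at $(z,u,u')$ are the triples of even numbers with sum in $4\Z$. Young subgroups give $4\Z$, as in Step 1. Hence $\KK(z)$ consists of the $\Delta$-invariant functions $f:X^z\times X^z\to2\Z$ such that
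$$f(x,y)\in4\Z\ \text{ if }x,y\notin\{u,u'\},\qquad f(z,u)+f(u,z)+f(u,u')\in4\Z.$$

We take the order $\eta',1,\eta$. The module for $\eta'$ has dimension one. The $\eta$-layer is $4$ times a full matrix ring over $\Z$. The layer of the trivial character consists of the matrices of sums $\sum_{x\in O,y\in O'}f(x,y)$, indexed by pairs of orbits, where $f$ is constant on each product of two even pairs. These sums are arbitrary, independent multiples of $4l_Ol_{O'}$, where $l_O=2$ for an even pair and $l_O=1$ otherwise. (The last condition on $f$ can be met by choosing $f(u,u')$, and $f(u,u)$ remains free.) So all three layers factorise.

\step{3} {\it A change of order.}

We name three partitions, and call those listed before them {\it high}:
$$\begin{array}{c|cccc}
&\text{high}&\nu&\mu&\kappa\\\hline
n=4&(4)&(2,2)&(3,1)&(2,1,1)\\
n=5&(5),\ (4,1),\ (3,2)&(2,2,1)&(3,1,1)&(2,1,1,1)
\end{array}$$
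We order the modules belonging to $g=1$ as in this table. Thus $\nu$ precedes $\mu$, against dominance.

Now let $g=(12)$. The last module belonging to $g$ corresponds to the sign character of $C=\Sym(n-2)$. Call it $\theta$. {\it We move $\theta$ to the very end of the order.} This does not affect the other layers treated so far.

The sign character occurs only in $X_\mu^g$ and $X_\kappa^g$, each of which is one regular $C$-orbit. Choosing base points $x_\mu$, $x_\kappa$ we have
$$\theta(a)_{ij}=\sum_{c\in C}{\rm sgn}(c)\,a_g(x_i,cx_j),\qquad i,j\in\{\mu,\kappa\}.$$
The stabiliser of $(x_i,x_j)$ has just one class of transpositions. So the trivial line bundle on its orbit maps to a matrix unit, and $\theta(\KK)=M_2(\Z)$. Thus the $\theta$-layer factorises.

Let $E=\End_G(\Z X)$. Since $a_g(x,y)\equiv a_1(x,y)$ modulo $2$, there is a surjective homomorphism $\rho:E\to M_2(\mathbb F_2)$ with $\rho(a_1)=\theta(a)\bmod2$. By Step 1, $\theta$ takes all values in $2M_2(\Z)$ on the elements with $a_1=0$. Hence
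$$\{a_1:\theta(a)=0\}=\ker\rho=:E'.$$
It remains to prove that the layers of $E'$ factorise. Note that $E'$ contains $e_\Delta$, and $e_\lambda$ for $\lambda\ne\mu,\kappa$, and that $\rho(e_\mu)\ne0$. As $V_\kappa$ has dimension one, its layer needs no attention.

We regard $X_\nu$ as the set of ordered pairs $(U,U')$ of disjoint $2$-subsets. Let $w\in e_\nu Ee_\nu$ exchange $U$ and $U'$. Then $X_\Delta=X_\nu/\langle w\rangle$. The pullback $\iota\in e_\nu Ee_\Delta$ identifies $\Z X_\Delta$ with the $w$-invariants, and $\iota\iota^*=1+w$. The constituents of $\Q X_\Delta$ are $\nu$ and the high partitions, once each. So $w$ acts as $1$ on the line $e_\nu V_\nu$ and as $-1$ on the line $e_\nu V_\mu$.

\step{4} {\it For high $\lambda$, the $\lambda$-layer of $E$, and hence of $E'$, is the image of $Ee_\lambda E$.}

Let $B$ be the layer, and let $L$ and $L'$ be the images of $Ee_\lambda$ and $e_\lambda E$. We first show that $e_\nu L$ has a basis permuted by $w$, and that its $w$-invariants lie in $\iota e_\Delta L$. This is clear for $\lambda=(n)$.

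In the other two cases $e_\nu L$ has rank two. It consists of restrictions of maps $\Z X_\lambda\to\Z X_\nu$ to the $\lambda$-isotypic sublattice. For $\lambda=(4,1)$, send a function $v$ on letters to the function $(U,U')\mapsto\sum_{i\in U}v(i)$. For $\lambda=(3,2)$, send a function $v$ on $2$-subsets to $(U,U')\mapsto v(U)$. In each case the restrictions of this map and of its $w$-translate are linearly independent modulo every prime. To see this, take $v=\delta_1-\delta_2$, respectively $v=\delta_{13}-\delta_{14}-\delta_{23}+\delta_{24}$, and evaluate at $(13,25)$ and $(25,13)$; in the first case use $45$ in place of $25$. So the two maps form a basis of $e_\nu L$, and the invariants are $(1+w)e_\nu L\subseteq\iota e_\Delta L$.

By Theorem \ref{donkin}, $e_iBe_j=e_iL\otimes L'e_j$ if $i,j\ne\Delta$. Whenever this holds for $(\nu,j)$, we get
$$\iota e_\Delta Be_j\subseteq(e_\nu L)^w\otimes L'e_j\subseteq\iota e_\Delta L\otimes L'e_j,$$
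so it holds for $(\Delta,j)$. Applying $*$ gives the pairs $(j,\Delta)$, and then the same argument gives $(\Delta,\Delta)$. This proves the assertion, and the high layers factorise by (1).

Let $P$ be the sum of the $Ee_\lambda E$ with $\lambda$ high. It follows that $P$ is the set of elements killing $V_\nu$, $V_\mu$ and $V_\kappa$. It also follows that $Pe_\nu$ is filtered by permutation lattices for $\langle w\rangle$, acting on the right. Thus $H^1(\langle w\rangle,Pe_\nu)=0$.

\step{5} {\it The elements of $E'$ which kill $V_\kappa$ form the ideal $Q=P+Ee_\nu E+Ee_\Delta E$.}

Clearly $Q$ lies in $E'$ and kills $V_\kappa$. By Theorem \ref{donkin}, every element of $E$ killing $V_\kappa$ lies in $Q+Ee_\mu E$. Moreover $\rho$ maps $(Q+Ee_\mu E)/Q$ onto $M_2(\mathbb F_2)$. So it is enough to show that this quotient has order at most $16$. This will follow if $Ee_\mu/Qe_\mu$ has dimension at most two over $\mathbb F_2$. We have $e_iEe_\mu\subseteq Q$ for $i\ne\mu,\kappa$, so two cases remain.

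Regard $X_\mu$ and $X_\kappa$ as the sets of sequences of $n-3$ and $n-2$ distinct letters. Let $h\in e_\nu Ee_\mu$ send a sequence to the sum of the $(U,U')$ such that $U$ contains its first entry and $U\cup U'$ contains no other entry. Then $h^*h-2e_\mu$ is summation over the first entry, which factors through $X_{(4)}$ or $X_{(4,1)}$. Hence $2e_\mu\in Q$. Since $e_\mu Ee_\mu\subseteq\Z e_\mu+P$, the image of $e_\mu Ee_\mu$ in $E/Q$ has order at most $2$.

The group $e_\kappa Ee_\mu$ has a basis indexed by the orbits on $X_\kappa\times X_\mu$. Summation over one entry of the short sequence lies in $P$. So, modulo $P$, we need only the orbits in which all entries of the short sequence occur in the long one. These are permuted transitively by the place permutations of $X_\kappa$. For a transposition $t$ of places, $1+t$ factors through $X_\nu$ and so lies in $Q$. Hence the image of $e_\kappa Ee_\mu$ in $E/Q$ is cyclic, and it is killed by $2$.

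\step{6} {\it The $\mu$-layer and the $\nu$-layer of $E'$ factorise.}

By Step 5 the $\mu$-layer is the image of $Ee_\nu E$, so it factorises by (1). We show that an element of $Q$ killing $V_\mu$ lies in $P+Ee_\Delta E$. The $\nu$-layer is then the image of $Ee_\Delta E$, and (1) applies again.

It suffices to treat $a\in Ee_\nu E$. Let $M=Ee_\nu$, let $M_0$ be the set of elements of $M$ killing $V_\mu$, and let $b_1,\dots,b_r$ be a basis of $M$ modulo $M_0$. The $b_ib_j^*$ act on $V_\mu$ by linearly independent maps. So if $a$ kills $V_\mu$ then $a\in M_0M^*+MM_0^*$.

Let $b\in M_0$. Then $b(1-w)$ kills $V_\nu$, $V_\mu$ and $V_\kappa$, so it lies in $Pe_\nu$. Since $H^1(\langle w\rangle,Pe_\nu)=0$, it equals $b'(1-w)$ for some $b'\in Pe_\nu$. Now $(b-b')w=b-b'$, so $b-b'$ factors through $X_\Delta$. Thus $M_0\subseteq P+Ee_\Delta E$. This ideal is stable under $*$, so it contains $a$.
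\end{proof}

\section{Calculations at a prime}

Let $\pp$ be a maximal ideal of $\OO$, with completion $\OO_\pp$ and normalised valuation ${\rm val}$. Put $J_\pp=\OO_\pp\otimes J$. This order is self-dual for $\tau$.

\begin{lemma}\label{local}
{\rm(i)} A finitely generated projective $J_\pp$-module is determined by its character.

{\rm(ii)} If $\val f_\chi=0$, then $\chi$ belongs to a direct factor of $J_\pp$ which is a matrix ring over $\OO_\pp$. Otherwise $\chi$ is not a projective character.

{\rm(iii)} Let $b$ be a block idempotent of $\OO_\pp W$. If $\val f_\chi=\val(|W|/\chi(1))$ for all $\chi$ in $b$, then $bJ_\pp=b\,\OO_\pp W$.
\end{lemma}

\begin{proof}
(i) The argument is essentially that of \cite{GR}. The localisation of $\OO_\pp\otimes_\OO A$ at $\pp$ is faithfully flat over $\OO_\pp$, and $\phi$ is an isomorphism over it by (J2). The module $\HH/[\HH,\HH]$ is free \cite[Section 8.2]{GP}. Hence $J_\pp/[J_\pp,J_\pp]$ is torsion free. Pairwise non-conjugate primitive idempotents are linearly independent in this quotient, as they are so modulo the radical. So their characters are linearly independent.

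(ii) The dual of a maximal order containing $J_\pp$ lies in $J_\pp$, which gives the first statement. For the second, an idempotent $e$ with character $\chi$ would have $\tau(e)=1/f_\chi\notin\OO_\pp$.

(iii) One order contains the other, and they have the same discriminant.
\end{proof}

Now let $E$ be any $\OO_\pp$-order which is self-dual for a form $\sum\chi/f_\chi$, with a total order on the $\chi$. Let $e_i$ represent the classes of primitive idempotents and put $m_i=\chi(e_i)$. If $m_i>0$, call $\chi$ a constituent of $e_i$. Let $B$ be the $\chi$-layer. Define $d_\chi(i,j)$ to be the valuation of the determinant of the pairing $(x,y)\mapsto\chi(xy)$ between $e_iBe_j$ and $e_jBe_i$.

\begin{lemma}\label{numerics}
{\rm(i)} We have $\sum_\chi d_\chi(i,j)=\sum_\chi\chi(e_i)\chi(e_j)\,\val f_\chi$. Reversing the order replaces $d_\chi(i,j)$ by $2m_im_j\val f_\chi-d_\chi(i,j)$.

{\rm(ii)} Let $m_i=1$. Then $d_\chi(i,i)$ is $0$ if $\chi$ is the last constituent of $e_i$, and is at least $2$ otherwise. It is $2\,\val f_\chi$ if $\chi$ is the first. If also $m_j=1$ and $j\ne i$, then $d_\chi(i,j)\ge1$.

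{\rm(iii)} Let $i\ne j$. Suppose that $e_i$, $e_j$ have just two common constituents, occurring once in each and with $\val f=2$. If $e_iEe_j$ is not the direct sum of its two isotypic parts, then the two values of $d(i,j)$ are $3,1$, in that order.

{\rm(iv)} Suppose that $\chi$ is the first or last constituent of $e_k$, and $m_k=1$. Then $B$ factorises provided that, for all constituents-sharing $i,j\ne k$ (that is, with $m_i,m_j>0$),
$$d_\chi(i,j)+m_im_jd_\chi(k,k)=m_jd_\chi(i,k)+m_id_\chi(j,k).$$
\end{lemma}

\begin{proof}
(i) The lattices $e_iEe_j$ and $e_jEe_i$ are dual, and each has the same volume as the direct sum of its layers. The dual of $B$ for the form $\chi/f_\chi$ is the $\chi$-layer for the reversed order.

(ii) The ring $e_iEe_i$ is local, and $\chi$ maps its radical into $\pp\OO_\pp$. The radical contains $e_iEe_jEe_i$, and every element which kills some constituent. The value at the first constituent follows by reversal.

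(iii) By hypothesis, the value at the first constituent strictly decreases on reversing the order. So it exceeds $2$, by (i). The two values are positive and have sum $4$.

(iv) The condition is invariant under reversal, and the dual of a lattice which factorises also factorises. So let $\chi$ be last, whence $d_\chi(k,k)=0$. Then $B$ contains the image $Be_k\otimes e_kB$ of $Ee_kE$. The right hand side is the valuation of the determinant for this sublattice. So the condition forces equality.
\end{proof}

If $\chi$ is a constituent of only one $e_i$, and $m_i=1$, then its layer factorises trivially. If it is a constituent of just $e_1$ and $e_2$, once in each, the condition in (iv) reads
$$d_\chi(1,1)+d_\chi(2,2)=2d_\chi(1,2).\eqno(3)$$
By a {\it line} $(\chi_1,\chi_2,\chi_3)$ we mean a block whose indecomposable projective characters are $\chi_1+\chi_2$ and $\chi_2+\chi_3$, with $\val f=1$ throughout. If $\chi_2$ lies between $\chi_1$ and $\chi_3$ in the order, then (3) reads $0+2=2\cdot1$, and all three layers factorise.

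\begin{proposition}\label{small}
The ring $J_\cc$ is good in the following cases: types $B_n$ and $F_4$ with two parameters; the exceptional cells of $E_7$ and $E_8$; types $A_n$ and $H_3$; and all cells of $H_4$ except that with $a$-value $6$.
\end{proposition}

\begin{proof}
With one exception, the left cells in $\cc$ all have the same character, and it is multiplicity free; see \cite{BI,Ge04,Lu84,Al87} and \cite[Section 5]{Ma}. By Lemma \ref{local}(i), $\OO_\pp\otimes J_\cc$ is then Morita equivalent to a commutative order, and any total order will do.

The exception is the family $\{6_1,12,6_2,16,4_1\}$ of $F_4$. Its $f$-values are $3,6,3,2,2$, and its left cell characters are $6_1+12+16$, $6_2+12+16$ and $4_1+16$ (\cite{Ge04}, \cite[Table 1]{Ge11}). By Lemma \ref{local}, the only block which is not a matrix ring is the line $(12,16,4_1)$ at the prime $2$, and the line $(6_1,12,6_2)$ at the prime $3$. So we may take the family in the order listed.
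\end{proof}

\section{The large family in type $H_4$}

Let $W$ have type $H_4$ and let $Y={\rm SL}_2(5)$. Then $W$ has a subgroup $(Y\times Y)/\{\pm1\}$ of index two, and a reflection interchanges the two factors. The irreducible characters of $Y$ are the even ones $1,3,\bar3,4,5$ and the odd ones $2,\bar2,4',6$, where a bar denotes Galois conjugation. We choose the notation so that $3=1+2$ as $2$-modular characters.

For distinct $\alpha,\beta$ of the same parity, let $[\alpha,\beta]$ be the character of $W$ induced from $\alpha\boxtimes\beta$. These sixteen characters form the family with $a$-value $6$, and we name them by their degrees. The table gives $f_\chi$ up to a unit of $\OO$, and the three left cell characters $\Pi_i$, of degrees $326$, $392$ and $436$. These data are in \cite{AL,Al87}; see also \cite{Al08} and \cite[Section 5]{Ma}.
{\small
$$\setlength{\arraycolsep}{2.5pt}
\begin{array}{c|ccccccccccc}
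\chi&6&8&8'&10&16&18&24&24'&30&40&48\\
&[1,3]&[1,4]&[2,\bar2]&[1,5]&[2,4']&[3,\bar3]&[3,4]&[2,6]&[3,5]&[4,5]&[4',6]\\\hline
f_\chi&30&8&10&10&20&10&120&30&30&40&12\\\hline
\Pi_1&0&1&1&0&0&1&1&1&1&1&2\\
\Pi_2&0&0&0&1&1&1&1&1&1&2&2\\
\Pi_3&1&0&0&0&1&0&1&1&2&2&2
\end{array}$$}%
The characters $6,16,24,24',30$ are irrational, and their conjugates have the same entries.

\begin{proposition}\label{H4}
All layers of $J_\cc$ factorise for the order
$$10,\ 18,\ \ov{16},\ \ov{24},\ 40,\ 24',\ 8',\ 48,\ 8,\ 24,\ \ov{24}{}',\ 16,\ 30,\ \ov{30},\ 6,\ \bar6.$$
\end{proposition}

\begin{proof}
By Lemma \ref{local}(ii) we need only consider primes $\pp$ over $2$, $3$ and $5$, and characters with $\val f_\chi>0$. The $\Pi_i$ are projective characters, and every indecomposable projective is a summand of one of them.

We shall use some blocks of $W$ of the form $[\beta,\beta']$, where $\beta\ne\beta'$ are blocks of $Y$ and $\beta$ has central defect group. Such a block is Morita equivalent, by induction, to the corresponding block of $(Y\times Y)/\{\pm1\}$. Its decomposition matrix is that of $\beta'$.

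\step{1} {\it The prime $3$.}

The characters $3,\bar3,6$ of $Y$ have defect zero, and the other blocks of $Y$ have Brauer trees $(1,5,4)$ and $(2,4',\bar2)$. Lemma \ref{local}(iii) gives the lines $(6,30,24)$, $(\bar6,\ov{30},\ov{24})$ and $(24',48,\ov{24}{}')$. These contain all the characters concerned. In each line, the middle character lies between the other two.

\step{2} {\it The prime $\sqrt5$.}

Here $\val f_\chi=2$ except for $8$ and $48$. Lemma \ref{local}(iii) applies to the block $\{10,40,30,\ov{30}\}$ of $W$. Its indecomposable projective characters are $10+40$ and $40+30+\ov{30}$. Only the layer of $40$ needs checking, and there (3) reads $0+4=2\cdot2$.

Separating the remaining characters by the action of $-1\in W$, we get from the $\Pi_i$ two pairs of projective characters:
$$18+\ov{24}+24,\quad\ov{24}+24+6+\bar6;\qquad 24'+8'+\ov{24}{}',\quad\ov{16}+24'+\ov{24}{}'+16.$$
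The residue field is $\mathbb F_5$, so we may choose the primitive idempotents in the form of $J_\pp$ over $\Z_5$. Hence projective characters are Galois stable. No $\chi+\bar\chi$ among the above is projective: the unit $f_\chi/5$ is congruent to its conjugate, so $1/f_\chi+1/f_{\bar\chi}$ is not integral. Thus the four displayed characters are indecomposable.

By Lemma \ref{numerics}(i),(ii), the values of $d(i,i)$ are $4,2,0$ when there are three constituents and $4,2,2,0$ when there are four. Let $e_1,e_2$ be the idempotents of either pair. The lattice $e_1J_\pp e_2$ is not the sum of its two isotypic parts, since Galois conjugation would exchange them while acting trivially modulo $\pp$. So the values of $d(1,2)$ are $3,1$. For the first pair, (3) reads $2+4=2\cdot3$ and $0+2=2\cdot1$. For the second it reads $4+2=2\cdot3$ and $0+2=2\cdot1$.

\step{3} {\it The prime $2$: the characters $8',10,18,6,24',30$ and their conjugates.}

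These are the members of the family in the principal block of $W$, and they have $\val f=1$. Let $e$ be a primitive idempotent here, with multiplicities $m_\chi$, one of which is $1$. We claim that its character is a sum of two distinct irreducibles. Let $M$ be a maximal order containing $eJ_\pp e$. The dual of $M$ is $2M$, so $eJ_\pp e/2M$ is a subalgebra of $M/2M$ of half the dimension. It is local with residue field $\OO/\pp$, so it can be made triangular with scalar diagonal. Hence
$$\tfrac12\sum m_\chi^2\le1+\tfrac12\sum m_\chi(m_\chi-1).$$
So $\sum m_\chi\le2$, and the claim follows from Lemma \ref{local}(ii).

Each of $8',10,6,\bar6$ occurs once in one $\Pi_i$, and not in the others. By Lemma \ref{local}(i) it lies in a unique indecomposable projective, and so remains simple for $J_\pp$ modulo $\pp$. By the claim it has a unique partner in that projective. The partners of $8'$ and $10$ are Galois stable, so both are $18$.

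The Brauer character of $6$ for $W$ is contained in that of its partner. It contains the trivial character, whereas those of $24'$ and $\ov{24}{}'$ do not. Also $6$ and $\bar6$ differ on elements of order $5$. So the partners of $6$ and $\bar6$ are $30$ and $\ov{30}$, in some order.

After these summands are removed, each $\Pi_i$ leaves $24'+\ov{24}{}'+30+\ov{30}$, which is a sum of two indecomposables. Neither is $24'+\ov{24}{}'$, as these two characters also differ on elements of order $5$. We obtain the line $(10,18,8')$ and two lines of the shape $(24',30,6)$, with bars in some positions. In each, the middle character lies between the other two.

\step{4} {\it The prime $2$: the remaining characters.}

These form the block $E$ of $\OO_\pp W$ arising from the block $\{4,4'\}$ and the principal block of $Y$, and Lemma \ref{local}(iii) applies. We have $\val f=2$ for $16,\ov{16},48$, and $\val f=3$ for $8,24,\ov{24},40$. The indecomposable projective characters, written in our order, are
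\begin{gather*}
e_0:\ \ov{24}+40+2\cdot48+8+24,\\
e_1:\ 40+48+24+16,\qquad e_2:\ \ov{16}+\ov{24}+40+48.
\end{gather*}
We claim that the numbers $d_\chi(i,j)$ are as follows.
$$\begin{array}{c|ccccccc}
&\ov{16}&\ov{24}&40&48&8&24&16\\\hline
(1,1)&&&6&2&&2&0\\
(2,2)&4&4&2&0&&&\\
(0,0)&&6&4&8&2&0&\\
(0,1)&&&5&4&&1&\\
(0,2)&&5&3&2&&&\\
(1,2)&&&4&1&&&
\end{array}$$
The first row is forced by Lemma \ref{numerics}(i),(ii). If $\ov{16}$ and $\ov{24}$ were interchanged, the second row would likewise be $6,2,2,0$. The interchange does not affect the last two entries, and this determines the second row.

Let $\bar E$ be the image of $E$ in the representations $8,24,\ov{24},40$. It is Morita equivalent to the principal block of $\OO_\pp\Alt(5)$, these characters corresponding to $1,3,\bar3,5$. That block is self-dual with $\val f=2$ throughout, and we apply Lemma \ref{numerics} to it. For any order, the values of $d(0,0)$ in $\bar E$ are $4,2,2,0$, and the one value of $d(1,2)$ is $2$.

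The projective cover of the trivial $\Alt(5)$-module is the permutation module on the vertices of the icosahedron. It is free over the group of order two generated by the antipodal map. Hence so is its direct summand $e_1\bar Ee_0$. The antipodal map acts as $-1$ on the constituent $3$ and as $1$ on the constituent $5$. So Lemma \ref{numerics}(iii) shows that the values of $d(0,1)$ in $\bar E$ are $3,1$, for either order. The same holds for $d(0,2)$.

In the last four rows, the only common constituent not belonging to $\bar E$ is $48$. So the entries to the right of $48$ may be computed in $\bar E$. An entry to the left of $48$ is $6$ minus the value computed in $\bar E$ for the reversed order. The entries at $48$ then follow from the sums in Lemma \ref{numerics}(i), which are $20,10,10,5$. This proves the claim.

Finally we apply Lemma \ref{numerics}(iv).
\begin{itemize}
\item For $\ov{24}$ and $24$ take $k=0$. The conditions are $4+6=2\cdot5$ and $2+0=2\cdot1$.
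\item For $40$ take $k=1$. The conditions are $4+6=2\cdot5$, $2+6=2\cdot4$ and $3+6=5+4$.
\item For $48$ take $k=2$, noting that $m_0=2$. The conditions are $8=2\cdot2+2\cdot2$, $2=1+1$ and $4=2+2\cdot1$.
\end{itemize}
The other three characters each occur once, in a single projective.
\end{proof}

\section{Cellularity of endomorphism algebras of parabolic permutation modules}

Propositions \ref{classical}, \ref{symmetric}, \ref{small} and \ref{H4} cover every two-sided cell. Together with Lemma \ref{basis} they give the following.

\begin{theorem}\label{Jcell}
Let $W$ be irreducible and not dihedral, with parameters as in Section 2. Then every $J_\cc$ is good, and $J$ is a cellular $\OO$-algebra.
\end{theorem}

For dihedral groups $\OO$ need not be a principal ideal domain, and we write down a basis directly.

\begin{lemma}\label{dihedral}
If $W$ is dihedral then $\HH$ has an adapted cellular basis.
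\end{lemma}

\begin{proof}
Let $S=\{s,t\}$, $m=m_{st}\ge3$ and $r=\lfloor(m-1)/2\rfloor$. There are $r$ irreducible representations of dimension two. In the $j$th, $c_s$ and $c_t$ have rank one, and $c_sc_t$ has trace
$$y_j=v_sv_t^{-1}+v_s^{-1}v_t+2\cos(2\pi j/m),$$
see \cite[Section 8.3]{GP}. Put $z_k=\prod_{j=1}^k(c_tc_s-y_j)\cdot c_t$. Then $z_k^*=z_k$ and $c_tc_sz_k=y_{k+1}z_k+z_{k+1}$. For $0\le k<r$, let $C^k$ be the cell with rows $(z_k,z_kc_s)$ and $(c_sz_k,c_sz_kc_s)$.

If $m$ is odd then $z_r$ kills every non-trivial irreducible representation. Comparing coefficients at the longest element, we see that it is a unit multiple of $x_S$. If $m$ is even, the same holds for $c_sz_r$ and $z_rc_s$. We take the cells in the order
$$x_S,\ C^{r-1},\dots,C^0,\ 1\quad(m\text{ odd}),\qquad x_S,\ z_r,\ C^{r-1},\dots,C^0,\ c_s,\ 1\quad(m\text{ even}).$$
The relations above give the cellular multiplication rule.

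The element $x_S$ and the alternating words in $c_s,c_t$ of length less than $m$ form a basis of $\HH$. For $m$ even, our elements are unitriangular with respect to it. For $m$ odd, define $z_k'$ by exchanging $s$ and $t$. Then $c_sz_kc_s=y_{k+1}z_k'+z_{k+1}'$, and $y_{k+1}=2+2\cos(2\pi(k+1)/m)$ is a unit. So we again have a basis. Finally, $c_s\HH$ is spanned by $x_S$ and the listed elements beginning with $c_s$, and likewise for $t$. So the basis is adapted.
\end{proof}

The Hecke algebra of a direct product is the tensor product of those of its factors. A tensor product of adapted cellular bases, ordered lexicographically, is an adapted cellular basis. So Theorem \ref{Jcell}, Lemma \ref{dihedral} and Proposition \ref{transfer} yield our main result.

\begin{theorem}\label{main}
Let $(W,S)$ be a finite Coxeter system. Let $R$ be a commutative $\OO$-algebra, with units $v_s$ depending only on the conjugacy class of $s\in S$. Then, for every finite list $\mathbf I$ of subsets of $S$, the algebra $S_R(\mathbf I)$ is cellular with respect to $*$. In particular the Hecke algebra $\HH_R$ is cellular.
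\end{theorem}

When all $v_s=1$, the module $x_I\HH_R$ is the permutation module on the cosets of $W_I$, and $*$ is transposition of matrices.

\begin{corollary}\label{perm}
For every parabolic $W$-set $\Omega$ and every commutative $\OO$-algebra $R$, the algebra $\End_W(R\Omega)$ is cellular with respect to transposition. If $W$ is a Weyl group, this holds for every commutative ring $R$.
\end{corollary}

We turn to quasi-heredity. Taking $R=\mathbb C$ shows that the non-empty cells correspond to the distinct irreducible constituents of $\mathbb C\Omega$. Over a field, the simple modules of $\End_W(k\Omega)$ correspond to the isomorphism classes of indecomposable summands of $k\Omega$. By \cite{KX}, a cellular algebra over a field is quasi-hereditary if and only if it has finite global dimension, if and only if it has as many simple modules as cells. This gives the following counterpart of \cite[Theorem 6.4]{Do}.

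\begin{corollary}\label{qh}
Let $k$ be a field which is an $\OO$-algebra, and let $\Omega$ be a parabolic $W$-set. The following are equivalent:

{\rm(i)} $\End_W(k\Omega)$ is quasi-hereditary;

{\rm(ii)} $\End_W(k\Omega)$ has finite global dimension;

{\rm(iii)} the number of isomorphism classes of indecomposable summands of $k\Omega$ equals the number of distinct irreducible constituents of $\mathbb C\Omega$.
\end{corollary}

\begin{remark}\rm
The ring $\OO$ cannot be made smaller. If $R$ is a subring of $\mathbb C$ and $RW$ is cellular, then the cell modules realise all irreducible characters over $R$. The values of the reflection character then show that $\OO\subseteq R$.
\end{remark}

\begin{remark}\rm
Parabolic subgroups cannot be replaced by arbitrary reflection subgroups. Let $W$ have type $G_2$ and let $k$ have characteristic $3$. Let $\Omega$ consist of the regular orbit and the cosets of the two reflection subgroups of type $A_2$. Then $k\Omega$ has indecomposable summands whose lifts have characters $\epsilon$, $\epsilon'$, $\epsilon+\varrho$ and $\epsilon'+\varrho$, where $\epsilon,\epsilon'$ are linear and $\varrho$ is the reflection character. These are linearly dependent, so $\End_W(k\Omega)$ has a singular Cartan matrix. By \cite{KX} it is not cellular.
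\end{remark}

\end{document}
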